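\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\G{{\bf G}_m}
\def\calo{{\mathcal O}}
\def\br{{\rm Br}\,}
\def\pic{{\rm Pic}}
\def\dv{{\rm div}\,}
\def\cores{{\rm cor}}

\title{Sums of squares on surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonsingular, totally positive definite ternary form of any degree over a number field is a sum of six squares of rational functions. Over $\Q$ this bound is optimal. We also show that a nonreal field of transcendence degree two over $\Q$ has level at most four, which Jannsen and Sujatha had obtained for certain classes of surfaces. Both proofs turn a path in a real parameter space into a global relation in Galois cohomology, by means of generalised Jacobians.
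\end{abstract}
\maketitle

\section{Introduction}

This paper applies a local-global principle for divisors on affine curves to Hilbert's 17th problem in two variables over a number field $k$.

Let us recall the quantitative form of the problem. The {\em Pythagoras number} of a field is the least $p$ such that every sum of squares is a sum of $p$ squares. The field is {\em nonreal} if $-1$ is a sum of squares, and its {\em level} is then the least number of squares needed for $-1$. By Artin's theorem, a polynomial over $k$ which is nonnegative at all real places is a sum of squares of rational functions. In one variable five squares suffice, by Pourchet \cite{pourchet}, and Benoist \cite{benoist} has extended this to all curves over $k$. In two variables Colliot-Th\'el\`ene and Jannsen \cite{ctj} showed that eight squares suffice, using Jannsen's cohomological Hasse principle \cite{jannsen}. On the other hand, Cassels' theorem \cite{cassels} shows that $x^2+y^2+7z^2$ is not a sum of five squares in $\Q(x,y,z)$.

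Our first result closes the gap between six and eight for nonsingular forms.

\begin{theo}\label{six}
Let $k$ be a number field, and let $f\in k[x,y,z]$ be a nonsingular form of even degree which is positive definite at every real place of $k$. Then $f$ is a sum of six squares in $k(x,y,z)$.
\end{theo}

Since Cassels' example is nonsingular, six cannot be replaced by five. We make no claim of optimality in each degree separately.

The theorem amounts to the vanishing of the symbol $(-1,-1,-1)$ in the function field of the threefold $u^2+w^2+f(x,y,1)=0$. This symbol does vanish over every completion of $k$. However, it has degree 3, whereas Jannsen's Hasse principle applies in degree $d+2$ to varieties of dimension $d$. The same difficulty occurs already for surfaces, where it is removed by our second result.

\begin{theo}\label{level}
Let $Y$ be a smooth, projective, geometrically connected surface over a number field $k$. The kernel of
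$$H^3(k,\Z/2)\to H^3(k(Y),\Z/2)$$
consists of the classes which vanish at all real places $v$ with $Y(k_v)\neq\emptyset$. In particular, every nonreal field of transcendence degree at most $2$ over $\Q$ has level at most $4$.
\end{theo}

The bound is attained by $\Q(\sqrt{-7})(x,y)$. The results of \cite{ctj} give the bound 8. The question whether 4 suffices belongs to Pfister's problems on sums of squares over number fields (see \cite{pfister}, Chapter 7). Jannsen and Sujatha \cite{js} answered it for a large class of surfaces, and we know of no published proof in general.

The arithmetic input is Proposition \ref{move}, which moves a divisor on a curve into the locus where a given Brauer class vanishes. Its proof follows the approximation method of Kato and Saito \cite{ks}, Salberger \cite{salberger} and Colliot-Th\'el\`ene \cite{ct}, and uses generalised Jacobians as in Moret-Bailly \cite{mb}. We apply it to curves parametrising equations $g$ of curves on a surface. The geometric input is a real path from $g$ to $-g$. For Theorem \ref{level} the path is easy to find, so we prove that theorem first, in Section \ref{seclevel}. For Theorem \ref{six} we use lines if $\deg f\equiv0\bmod 4$, and conics if $\deg f\equiv 2\bmod 4$. The second case needs an additional argument at the finite places.

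We write $H^j(F)$ for $H^j(F,\Z/2)$, and $K(i)$ for the algebra $K[X]/(X^2+1)$, with conjugation denoted by a bar. Two standard theorems will be used throughout. By Tate, $H^3(k)$ is the direct sum of the groups $H^3(k_v)=\Z/2$ over the real places; we denote by $\omega_v$ the nonzero class supported at $v$. By Merkurjev and Suslin \cite{ms}, in characteristic $0$ the map $H^3(F)\to H^3(F,\mu_n^{\otimes2})$ is injective for $n$ even, and $a\in F^\times$ is a reduced norm from a quaternion algebra $A$ if and only if $A\cup(a)=0$.

\section{Preliminaries on Brauer classes over curves}\label{seccurves}

Let $C$ be a smooth, projective, geometrically connected curve over $k$, let $\partial\subset C$ be a nonempty reduced divisor, and put $C^\circ=C\setminus\partial$. Denote by $\pic(C,\partial)$ the group of divisors on $C^\circ$ modulo divisors of functions equal to $1$ on $\partial$. It also classifies line bundles trivialised along $\partial$, and its degree zero part is the group of rational points of the generalised Jacobian with modulus $\partial$. The same notation applies to $C_v=C\times_kk_v$.

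Fix $\gamma\in\br C^\circ$ and an even integer $n>0$ with $n\gamma=0$. We call a divisor on $C^\circ$ or $C^\circ_v$ {\em split} if $\gamma$ vanishes at every point of its support.

\begin{prop}\label{move}
Assume that $k$ has a complex place. Let $\Xi$ be a divisor on $C^\circ$ whose class in $\pic(C_v,\partial)/n$ contains a split divisor for every place $v$. Then its class in $\pic(C,\partial)/n$ contains a split divisor.
\end{prop}

\begin{proof}
Fix a closed point $x_0$ of $C^\circ$. Choose a finite set $S$ of places, containing the archimedean ones, such that $C$ has a smooth projective model $\mathcal C$ over $\calo_{k,S}$ with the following properties: the closure of $\partial$ is \'etale, it is disjoint from the closures of $x_0$ and of the support of $\Xi$, and $\gamma$ extends to its complement. Let $D$ be a large multiple of $x_0$. For a divisor $B$ on $C^\circ$, let $V(B)$ be the affine space of functions in $H^0(C,\calo(B))$ equal to $1$ on $\partial$. Call $\varphi\in V(\Xi+nD)(k_v)$ {\em good} if the effective divisor $\dv\varphi+\Xi+nD$ is split.

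We first check that goodness is an open condition. Let $\varphi_j\to\varphi$ be a convergent sequence such that each section $\varphi_j$ has a zero $x_j$ with $\gamma(x_j)\neq0$. There are only finitely many extensions of $k_v$ of bounded degree. After passing to a subsequence, the $x_j$ therefore have the same residue field $K$ and converge to some $x\in C(K)$. This point is a zero of the section $\varphi$, so it lies in $C^\circ(K)$. As evaluation of $\gamma$ is locally constant, we have $\gamma(x)\ne0$ in $\br K$. Hence $\varphi$ is not good.

Next we construct a good element for each non-complex $v\in S$. By assumption $\Xi+\dv\psi=E+nE'$ on $C_v$, where $\psi=1$ on $\partial$ and $E$ is split. Changing $E'$, we may assume $E$ effective. For $D$ large, Riemann--Roch and Bertini give $u\in V(E'+D)(k_v)$ such that $B=\dv u+E'+D$ is reduced and disjoint from $E$.

If $v$ is real, choose a section $u'$ of $\calo(E'+D)$ which vanishes on $\partial$ and at no point of $B$. The section $u^n+u'^n$ has no real zero, so $\psi(u^n+u'^n)$ is good.

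If $v$ is finite, let $\pi$ be a uniformiser of $k_v$, and let $s$ be a function which is a local parameter at all points of $B$. For $D$ large, there is $\theta\in H^0(C_v,\calo(E+nB-\partial))$ such that $(s^n\theta)(b)$ is a uniformiser of $k_v(b)$ for each $b\in B$. We claim that
$$\varphi_j=\psi u^n(1+\pi^{nj}\theta)$$
is good for $j$ large. Otherwise we obtain, as above, zeros $x_j\to x$ in $C(K)$ with $\gamma(x)\neq0$. Since $E$ is split, $x$ lies above some $b\in B$. The equation $s(x_j)^n=-\pi^{nj}(s^n\theta)(x_j)$ shows that the valuation in $K$ of $(s^n\theta)(b)$ is divisible by $n$. So $n$ divides $[K:k_v(b)]$, which forces $\gamma(x)=0$, a contradiction.

For $D$ large, the bundle $\calo(\Xi+nD-\partial)$ has trivial $H^1$ on all fibres of $\mathcal C$, so $V(\Xi+nD)$ has $S$-integral points. Strong approximation away from a complex place now gives an $S$-integral $\varphi\in V(\Xi+nD)(k)$ which is good at all $v\in S$. Let $x$ be a point of $\dv\varphi+\Xi+nD$. The class $\gamma(x)\in\br k(x)$ vanishes above $S$. It vanishes at the other places as well, because the closure of $x$ in $\mathcal C$ does not meet that of $\partial$. Thus $\gamma(x)=0$ by the Hasse principle for Brauer groups.
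\end{proof}

The next two lemmas will serve to verify the local assumptions.

\begin{lem}\label{reallocal}
If $v$ is real, two points in the same connected component of $C^\circ(k_v)$ have the same class in $\pic(C_v,\partial)/n$.
\end{lem}

\begin{proof}
Their difference lies in the identity component of the real Lie group of points of the generalised Jacobian, and this component is divisible.
\end{proof}

We denote by $r_x$ the residue map at a closed point $x$ of a curve.

\begin{lem}\label{goodlocal}
Let $n=2$, and let $v$ be a finite place not above $2$. Assume that $C_v$ has a smooth projective model over $\calo_v$ in which the closure of $\partial$ is \'etale, and that $\gamma$ extends to the complement of this closure. Let $m\in C^\circ(k_v)$. For a closed point $x$ of $\partial_v$, let $m\cdot x$ be the length of the intersection of the closures of $m$ and $x$.
\begin{enumerate}
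\item If $\gamma(m)\neq0$, then $m\cdot x\neq0$ for exactly one $x$. This point is $k_v$-rational, and $m\cdot x$ is odd.
\item Let $\varphi$ be a function invertible along $\partial_v$. Assume that for each $x$, either $r_x(\gamma)=0$ or $m\cdot x+v(\varphi(x))$ is even. Then the class of $m+\dv\varphi$ in $\pic(C_v,\partial)/2$ contains a split divisor.
\end{enumerate}
\end{lem}

\begin{proof}
The field $k_v(x)$ is unramified over $k_v$, and by purity $r_x(\gamma)$ is an unramified character. On the henselisation of the model at the reduction of $x$ we thus have $\gamma=r_x(\gamma)\cup(s)$, where $s$ is an equation for the closure of $x$. Moreover, $\gamma$ vanishes at every closed point of $C_v$ whose closure avoids that of $\partial$. This gives (1).

For each $x$, choose a closed point $y_x$ of $C^\circ_v$ with residue field $k_v(x)$ whose closure meets that of $x$ with length one. If $r_x(\gamma)=0$, then $y_x$ is split. The class of $m+\dv\varphi$ is given by the bundle $\calo(m)$ on the model, together with a trivialisation along $\partial_v$ of order $m\cdot x+v(\varphi(x))$ at $x$. Subtract the corresponding multiples of the $y_x$, each of which is split or even. We obtain a line bundle on the model which is trivialised along the closure of $\partial$. After twisting by a large horizontal divisor disjoint from that closure, the trivialisation extends to a global section. The remaining class is therefore represented by a divisor whose closure avoids that of $\partial$, and such a divisor is split.
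\end{proof}

Now let $F$ be the function field of a geometrically integral $k$-variety. Call a closed point of $C_F$ {\em constant} if it comes from a closed point of $C$. Let $G\in F(C)^\times$ satisfy the following condition.

\smallskip
\noindent $(*)$ {\em The function $G$ is invertible at the constant points of $C^\circ_F$, and $\gamma$ vanishes at each nonconstant zero or pole of $G$.}
\smallskip

\noindent Define a homomorphism $\rho$ from divisors on $C^\circ$ to $H^3(F,\mu_n^{\otimes2})$ by
$$\rho(x)=\cores_{F(x)/F}\big(\gamma(x)\cup(G(x))\big).$$

\begin{lem}\label{recip}
For $\varphi\in k(C)^\times$ invertible along $\partial$ we have
\begin{equation}\label{recipeq}
\rho(\dv\varphi)=\pm\sum_{x\in\partial}\cores_{F(x)/F}\,r_x\big(\gamma\cup(G)\cup(\varphi)\big),
\end{equation}
and the terms with $\varphi(x)=1$ vanish. Consequently, under the assumptions of Proposition \ref{move} we have $\rho(\Xi)=0$.
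\end{lem}

\begin{proof}
The corestrictions of the residues of $\gamma\cup(G)\cup(\varphi)$ at the closed points of $C_F$ add up to zero, by the reciprocity law for curves (\cite{rost}, Proposition 2.2). At a nonconstant point, $\varphi$ is invertible and the residue vanishes by $(*)$. The constant points of $C^\circ_F$ contribute $\pm\rho(\dv\varphi)$, whence (\ref{recipeq}). If $\varphi(x)=1$, then $\varphi$ is an $n$-th power in the completion at $x$, so the residue there is zero. Thus $\rho$ factors through $\pic(C,\partial)/n$, and it kills split divisors by definition.
\end{proof}

\section{A criterion in terms of real paths}

We keep the field $F$. Let $M$ be a smooth quasi-projective $k$-variety with a free action of $\G$, and let $\gamma\in\br M$ be pulled back from the quotient. Let $G$ be a regular function on $M_F$ such that
\begin{itemize}
\item $G(am)=aG(m)$ for $a$ in $\G$;
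\item $G$ is nonzero at the points coming from closed points of $M$;
\item $\gamma$ vanishes at every point of $M_F$ where $G$ does.
\end{itemize}

\begin{prop}\label{crit}
Let $v$ be a real place. Assume that there is $m\in M(k_v)$ with $\gamma(m)\neq0$ such that $m$ and $(-1)m$ lie in the same connected component of $M(k_v)$. Then $\omega_v$ vanishes in $H^3(F)$.
\end{prop}

\begin{proof}
If $v'$ is a real place above $v$ of a finite extension of $k$, the corestriction of $\omega_{v'}$ is $\omega_v$. So we may replace $k$ by any finite extension inside $k_v$. Real algebraic points being dense in $M(k_v)$, we may first assume $m\in M(k)$. By Krasner's lemma and weak approximation, a further extension ensures that $k$ has a complex place and that $\gamma(m)$ vanishes at all finite places. Choose $a\in k^\times$ negative at $v$ and positive at the other real places. Then $\gamma(m)\cup(a)=\omega_v$, and $m$ and $am$ lie in the same component of $M(k_w)$ for every real place $w$.

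We construct a curve in $M$ on which they are still connected at all real places. Define the boundary of $M$ in its projective closure by forms of equal degree, and remove the zero locus of the sum of their squares. This leaves an affine open subset containing all real points. Let $d$ be its dimension at $m$. For each real $w$, join $m$ to $am$ by an embedded smooth arc in $M(k_w)$. In a tubular neighbourhood, a slight extension of this arc is cut out transversally by $d-1$ smooth functions. Approximate these in the $C^1$ topology by polynomials vanishing at $m$ and $am$. By weak approximation we can use the same polynomials, with coefficients in $k$, for all $w$. By the implicit function theorem, their common zero scheme contains for each $w$ an arc from $m$ to $am$, along which it is smooth of dimension one.

Let $C^\circ$ be the connected component through $m$ of the smooth locus of this scheme. It is a geometrically connected affine curve containing all the arcs. Let $C$ be its smooth completion and $\partial=C\setminus C^\circ$. The divisor $\Xi=[am]-[m]$ is split at the finite and complex places, and trivial modulo $n$ at the real places by Lemma \ref{reallocal}. Condition $(*)$ holds, so Lemma \ref{recip} gives
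$$0=\rho(\Xi)=\gamma(m)\cup(aG(m))-\gamma(m)\cup(G(m))=\gamma(m)\cup(a).$$
Hence $\omega_v$ vanishes in $H^3(F,\mu_n^{\otimes2})$, and therefore in $H^3(F)$.
\end{proof}

\section{Proof of Theorem \ref{level}}\label{seclevel}

If $Y(k_v)\neq\emptyset$, the ordering $v$ extends to $F=k(Y)$, so a class in the kernel vanishes at $v$. It remains to prove that $\omega_v$ dies in $F$ when $Y(k_v)=\emptyset$. We identify $k_v$ with $\R$.

Choose a very ample bundle $\mathcal L$ on $Y$ which separates $1$-jets at any two geometric points. Let $U$ be the open subset of the affine space $H^0(Y,\mathcal L)$ formed by the sections $g$ whose zero scheme $\Lambda_g$ is a smooth curve. These curves are geometrically connected.

\begin{lem}\label{conn}
The manifold $U(\R)$ is connected.
\end{lem}

\begin{proof}
Every $y\in Y(\C)$ differs from its conjugate, so real sections surject onto the $1$-jets at $y$. Being singular at $y$ thus imposes six real linear conditions. As $Y(\C)$ has real dimension four, the complement of $U(\R)$ is a semi-algebraic set of codimension at least two.
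\end{proof}

Fix $g\in U(\R)$. The curve $\Lambda=\Lambda_g$ has no real point, so $-1$ is a sum of two squares in $\R(\Lambda)$ by Witt \cite{witt}. The last map in the exact sequence
$$0\to\pic\,\Lambda\to{\bf Pic}_{\Lambda/\R}(\R)\to\br\R\to\br\Lambda$$
is therefore zero. Choose $\lambda\in{\bf Pic}_{\Lambda/\R}(\R)$ with nonzero image in $\br\R$, and let $d$ be its degree.

Let $M\to U$ be the degree $d$ component of the relative Picard scheme of the family $(\Lambda_g)$. It is smooth and projective over $U$, and $\G$ acts on it by scaling $g$. The relative version of the above sequence attaches to the tautological point a class $\gamma\in\br M$. This class comes from $M/\G$, and it vanishes on the pullback of the family to $M$. Let $G$ be the value of $g$ at the generic point of $Y$, in a fixed trivialisation of $\mathcal L$. A point of $M_F$ where $G=0$ lies on that pullback. So we are in the situation of Proposition \ref{crit}.

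Put $m=(g,\lambda)$. By Lemma \ref{conn} there is a path from $g$ to $-g$ in $U(\R)$. Since $M(\R)\to U(\R)$ is a proper submersion, it lifts to a path from $m$ to some $(-g,\lambda')$. The value of $\gamma$ is constant along the path, so $\lambda'-\lambda$ is the class of a divisor of degree zero on $\Lambda$. Such a divisor is a sum of divisors $(p+\bar p)-(q+\bar q)$ with $p,q\in\Lambda(\C)$. As $\Lambda(\C)$ is connected, $\lambda$ and $\lambda'$ lie in the same component of the fibre. Hence $m$ is connected to $(-g,\lambda)$, and Proposition \ref{crit} shows that $\omega_v$ dies in $F$.

For the last assertion of the theorem, we may pass to a finitely generated nonreal subfield and then adjoin variables, which does not change its level. So the field is of the form $k(Y)$, with $Y(k_v)=\emptyset$ for all real $v$. Then $(-1,-1,-1)=\sum\omega_v$ vanishes in $k(Y)$. Thus $-1$ is a reduced norm from $(-1,-1)$, that is, a sum of four squares. \qed

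\section{Restriction to lines and conics}\label{secconics}

We turn to Theorem \ref{six}. If $k$ is totally imaginary, it has level at most four, and five squares suffice in all its extensions. So assume that $k$ has a real place. Write $\deg f=2e$, let $\Gamma\subset\P^2$ be the curve $f=0$, and put
$$\beta=(-1,-f/z^{2e})\in\br(\P^2\setminus\Gamma).$$
From now on $F$ is the function field of the conic of $\beta$ over $k(\P^2)$.

It is enough to show that $(-1,-1,-1)$ vanishes in $F$. Indeed, the Pfister form $8\langle1\rangle$ is anisotropic over $k(\P^2)$, and it then becomes hyperbolic over the function field of $\langle1,1,f/z^{2e}\rangle$. By the Cassels--Pfister subform theorem (\cite{lam}, Chapter X, \S4) it contains the latter form, and we conclude by Witt cancellation. By Springer's theorem we are also free to pass to an extension of $k(\P^2)$ of odd degree.

Fix a real place. If $\Lambda$ is a real line, or a smooth conic with real points, we call the two components of $\Lambda(\C)\setminus\Lambda(\R)$ its {\em halves}. We consider three manifolds of pairs $(g,H)$, where $g$ is a real form and $H$ is a half of the curve $\Lambda_g$ it defines.
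\begin{itemize}
\item In $\Omega_0$ the form $g$ is linear, and $H$ is the set of points $[u+iw]$ such that $g$ is a positive multiple of $\det(u,w,\cdot)$. Replacing $g$ by $-g$ exchanges the halves.
\item In $\Omega_+$ (resp.\ $\Omega_-$) the form $g$ is quadratic, nondegenerate and indefinite, it is positive (resp.\ negative) inside the oval $\Lambda_g(\R)$, and $H$ is either half.
\end{itemize}
We have $\Omega_0=\R^3\setminus\{0\}$ and $\Omega_\pm\cong{\rm GL}_3^+(\R)/{\rm SO}(2,1)^\circ$, so all three are simply connected. In each of them, let $\Delta$ be the closed subset where $f$ has a multiple zero on $H$. Let $\Delta'\subset\Delta$ be the subset where $f$ has on $H$ either two multiple zeros or a zero of order at least three. We say that $f$ is in {\em general position} if, at all real places and in all three cases, $\Delta$ has codimension at least $2$ and $\Delta'$ has codimension at least $4$.

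\begin{lem}\label{genpos}
There is an endomorphism $\Phi$ of $\P^2_k$, given by forms of degree $7$, such that $f\circ\Phi$ is nonsingular and in general position.
\end{lem}

\begin{proof}
Nonsingularity holds for $\Phi$ in a nonempty Zariski open set, by Kleiman's transversality theorem. Fix a real place, a pair $(g,H)$, and an effective divisor $E$ of degree at most $4$ on $H$. Forms of degree $7$ separate subschemes of length at most $8$, such as $E+\bar E$. So real forms of degree $7$ surject onto the complex sections over $E$. Since $f$ is a submersion on $\C^3\setminus\{0\}$, the vanishing of $f\circ\Phi$ on $E$ is a condition of real codimension $2\deg E$ on $\Phi$. Letting $E$ run through the divisors $2p$, $3p$ and $2p+2q$, we obtain conditions of codimension at least $2$, $4$ and $4$ on $(\Phi,g,H)$. The required bounds therefore hold for $\Phi$ outside a semi-algebraic set with empty interior. We conclude by weak approximation.
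\end{proof}

The map $\Phi$ has degree $49$. Hence we may and shall assume that $f$ is in general position and that $e\geq7$.

\begin{lem}\label{mono}
Let $\Omega$ be one of $\Omega_0,\Omega_+,\Omega_-$, and fix $j$. Consider the triples $(g,H,Z)$ where $(g,H)\in\Omega\setminus\Delta$, and $Z$ is a set of representatives of $(\Lambda_g\cap\Gamma)(\C)$ modulo conjugation having exactly $j$ points in $H$. They form a connected manifold.
\end{lem}

\begin{proof}
It suffices to show that $\pi_1(\Omega\setminus\Delta)$ acts on $H\cap\Gamma(\C)$ through the full symmetric group. As $\Omega$ is simply connected, this fundamental group is generated by meridians around points of $\Delta\setminus\Delta'$. Each of these acts trivially or as a transposition, so we only need transitivity.

The group ${\rm GL}_3^+(\R)$ acts transitively on the triples $(g,H,p)$ with $(g,H)\in\Omega$ and $p\in H$, and the stabiliser of a nonreal point of $\P^2(\C)$ is connected. So these triples form a fibre bundle with connected fibres over $\P^2(\C)\setminus\P^2(\R)$. Its restriction to $\Gamma(\C)$ is a connected manifold, which has the dimension of $\Omega$ and maps to $\Omega$ with finite fibres. Removing the preimage of $\Delta$ does not disconnect it, and transitivity follows.
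\end{proof}

Now let $\Lambda$ be a line or a smooth conic over an extension $K$ of $k$, and let $Z$ be an effective divisor over $K(i)$ with $Z+\bar Z=\Lambda\cap\Gamma$. Then $Z$ is the zero divisor of a section $h$ of $\calo_\Lambda(e)$ over $K(i)$, and
\begin{equation}\label{normeq}
f|_\Lambda=c\,h\bar h\qquad\hbox{with }c\in K^\times.
\end{equation}
The class $(-1,-c)\in\br K$ does not depend on $h$, and it agrees with $\beta$ on $\Lambda\setminus\Gamma$. The same construction works over a local ring in which $2$ is invertible, as long as $\Lambda$ and $\Gamma$ are smooth over it. In families, $(-1,-c)$ is thus unramified wherever $\Lambda$ is smooth.

\section{Proof of Theorem \ref{six}}

\subsection*{The case of even $e$}
Let $M$ be the variety of pairs $(g,Z)$, where $g$ is a linear form with $\Lambda_g$ transverse to $\Gamma$, and $Z+\bar Z=\Lambda_g\cap\Gamma$. It is \'etale over the space of linear forms. Put $\gamma=(-1,-c)$, and let $G$ be the value of $g/z$ at the generic point of $\P^2$. At a point of $M_F$ where $G=0$ we have $\gamma=\beta=0$.

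At a real place $v$, take a point $m=(g,Z)$ such that $Z$ has $e/2$ points in each half. Then $\gamma(m)\ne0$ because $c>0$, and $m$ is connected to $(-g,Z)$ by Lemma \ref{mono}. By Proposition \ref{crit} every $\omega_v$ dies in $F$, and so does their sum $(-1,-1,-1)$.

\subsection*{The case of odd $e$}
There is now no such balanced $Z$, and we treat all real places at once, using a family of conics. We begin with a local statement.

\begin{lem}\label{oddpoint}
Let $K$ be a nonarchimedean completion of $k$. Then $\beta$ vanishes at some closed point of odd degree of $(\P^2\setminus\Gamma)_K$.
\end{lem}

\begin{proof}
This is clear if $-1$ is a square in $K$. It is also clear if $\Gamma_K$ has a point of odd degree, because $f$ takes all square classes near such a point. So assume neither holds, and let $A$ be the quaternion division algebra over $K$. By the theorem of Roquette and Lichtenbaum \cite{licht}, the kernel of $\br K\to\br K(\Gamma)$ has order equal to the index of $\Gamma_K$, so it contains $A$. Hence $A\cup(-f/z^{2e})$ is unramified on $\P^2_K$, and comes from $H^3(K)=0$. Therefore $-f/z^{2e}$ is represented by the norm form of $A$, which we write as $\langle1,1,b,b\rangle$.

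On a suitable smooth blow-up of $\P^2_K$ we thus obtain a line bundle $\mathcal H$, sections $h_1,\dots,h_4$ of $\mathcal H$ and a nonzero section $w$ of $\mathcal H(-e)$, with no common zero, such that
$$h_1^2+h_2^2+bh_3^2+bh_4^2=-fw^2.$$
The closed points of the divisor $w=0$ split $A$, so they have even degree. This divisor therefore has even intersection number with every divisor, and $\mathcal H^2\equiv e^2\equiv1\bmod2$. So the locus $h_3=h_4=0$ contains a point of odd degree. At that point $w\neq0$ and $f\neq0$, and $-f$ is a sum of two squares.
\end{proof}

\noindent{\em Step 1: Families of conics.} Let $N$ be odd, let $\ell$ be a linear form over $k(i)$, and let $g_1,\dots,g_N$ be quadratic forms over $k$. Assume that the lines $\ell=0$ and $\bar\ell=0$ are distinct and transverse to $\Gamma$, and let $P$ be their common point. We use the same letters for these lines and their equations. Put
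$$g(t)=\ell\bar\ell+g_1t+\dots+g_Nt^N,$$
viewed as a section of $\calo(N,2)$ on $\P^1\times\P^2$, and let $B\subset\P^1\times\Gamma$ be its zero scheme. Call $g$ {\em admissible} if
\begin{enumerate}
\item[(a)] $g(t)\neq0$ for all $t$, the curve $B$ is smooth, and every geometric fibre $B_t$ has at least $4e-1$ points;
\item[(b)] $\det g(t)$ has only simple zeros, none of them at $\infty$;
\item[(c)] $B_t$ is reduced at $t=\infty$ and at the nonzero roots of $\det g(t)$.
\end{enumerate}
The definition also makes sense over other fields. In characteristic zero, general $g_1,\dots,g_N$ make $g$ admissible, whether or not $P\in\Gamma$. Away from $t=0$ this follows from Bertini's theorem, because the conics meeting $\Gamma$ in fewer than $4e-1$ points, and the singular conics not transverse to $\Gamma$, form sets of codimension at least two. At $t=0$ it suffices that $g_1(P)\neq0$.

Suppose that $g$ is admissible and $P\notin\Gamma$. The pairs $(t,Z)$ with $Z+\bar Z=B_t$ form the projective curve
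$$\widetilde C=\P^1\times_{\Gamma^{(4e)}}R_{k(i)/k}\,\Gamma^{(2e)},$$
where $\Gamma^{(j)}$ denotes a symmetric power. It is \'etale over $\P^1$ where $Z$ and $\bar Z$ are disjoint, and \'etale locally isomorphic to $B$ elsewhere, so it is smooth. Let $C$ be its connected component through the rational point $m=(0,\ell\cap\Gamma)$. Put
$$\gamma=(-1,-c)+\delta\in\br k(C),$$
where $c$ is given by (\ref{normeq}) and $\delta$ is the class of the conic $\Lambda_{g(t)}$. This class is unramified where the conic is smooth, and it agrees with $\beta$ on the generic conic.

Let $x\in C$ lie above a root of $\det g(t)$. Its conic is a pair of lines $L_1,L_2$, which Galois permutes through a character $\chi_x\in H^1(k(x))$. If $Z$ has $a\leq e$ points on $L_1$ and $2e-a$ on $L_2$, we say that $x$ has {\em type} $a$.

\begin{lem}\label{residues}
The residue $r_x(\gamma)$ is $0$ if $a$ is even, $(-1)$ if $a$ is odd and $a<e$, and $\chi_x$ if $a=e$. Moreover $\gamma(m)=\beta(P)$.
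\end{lem}

\begin{proof}
The map $C\to\P^1$ is \'etale at $x$. So the total space of the conics is regular above $x$, and $r_x(\delta)=\chi_x$. If $a<e$, the divisor $Z$ distinguishes the two lines, while $\bar Z$ has $a$ points on $L_2$. Hence $\chi_x=(-1)$ in this case.

Let $n_1,n_2$ be the orders of $h$ along $L_1,L_2$. Computing the degree of $\calo(e)$ on $L_1$ gives $e=a-n_1+n_2$. Suppose that $-1$ is not a square in $k(x)$. If $a<e$, conjugation exchanges the lines, and if $a=e$ we have $n_1=n_2$. In both cases $h\bar h$ has order $n_1+n_2\equiv a-e\bmod2$ along the fibre. So $r_x(-1,-c)=(a-e)(-1)$, a formula which holds trivially when $-1$ is a square. As $e$ is odd, the first assertion follows. The second is obtained by evaluating $\gamma=\beta$ at the node of the conic above $m$, where both classes are unramified.
\end{proof}

Let $\partial\subset C$ consist of the points of odd type and the points above $\infty$. Then $\gamma\in\br C^\circ$ and $m\in C^\circ(k)$. The map $p\mapsto(0,\ \ell\cap\Gamma-p+\bar p)$ identifies $R_{k(i)/k}(\ell\cap\Gamma)$ with a finite subscheme $\zeta\subset\widetilde C$, whose points have type $1$.

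\medskip
\noindent{\em Step 2: The real path.} At a real place, consider the following condition on $(\ell,g_1,\dots,g_N)$.

\smallskip
\noindent (R) {\em For real $t$, including $\infty$, the scheme $B_t$ is reduced. The real roots of $\det g(t)$ are simple and finite. The loop going once around $\P^1(\R)$ from $0$, in the increasing direction, lifts to a path in $\widetilde C(\R)$ from $m$ to a point of $\zeta$. Each singular conic in the interior of this path either has even type, or has type $e$ and consists of two real lines.}
\smallskip

This is an open condition, and we show that it can be satisfied. It is enough to construct a smooth map $\sigma$ from $\R$ to real quadratic forms, with $\sigma(0)=\ell\bar\ell$ and $\sigma(\vartheta+\pi)=-\sigma(\vartheta)$, which has the corresponding properties on $[0,\pi]$. Indeed, $\sigma$ can then be approximated in the $C^1$ topology, keeping $\sigma(0)$ fixed, by a homogeneous polynomial of any large odd degree in $(\cos\vartheta,\sin\vartheta)$. We then put $t=\tan\vartheta$.

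Let $q=x^2+y^2+z^2$. Start along $\ell\bar\ell+\varepsilon q$, letting $\varepsilon$ increase from $0$ and then decrease through $0$ to a small negative value. This crosses one point of type $0$. We arrive in $\Omega_-$, with all $2e$ points of $Z$ in one half $H$. Say that we are in state $(\pm,j)$ if $(g,H)\in\Omega_\pm$ and $Z$ has $j$ points in $H$. By Lemma \ref{mono} we can move freely within a state.

Next consider crossing a pair of real lines transverse to $\Gamma$, say through the forms $xy-\varepsilon z^2$. The sign inside the oval changes with that of $\varepsilon$. On $xy=\varepsilon$, the imaginary parts of $x$ and $y$ have equal or opposite signs according to the sign of $\varepsilon$. So a half $H$ is close to the union of a half of each line, and the crossing keeps the first of these and replaces the second by its conjugate. If they contain $j_1$ and $j_2$ points of $Z$, the state changes from $(\pm,j_1+j_2)$ to $(\mp,j_1+e-j_2)$. We make three such crossings, with $(j_1,j_2)$ equal to $(e,e)$, $(\frac{e+1}2,\frac{e-1}2)$ and $(1,e)$:
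$$(-,2e)\longrightarrow(+,e)\longrightarrow(-,e+1)\longrightarrow(+,1).$$
Finally, move to $-\ell\bar\ell+\varepsilon q$ with $\varepsilon>0$ small and $H$ close to the line $\bar\ell$, and let $\varepsilon$ decrease to $0$. The path ends at $-\ell\bar\ell$, at a point of $\zeta$. Its two ends fit together to give an antiperiodic map. After smoothing and reparametrising, we obtain $\sigma$.

\medskip
\noindent{\em Step 3: Global choices.} Fix an odd $N$, and data satisfying (R) at each real place. There is a finite set $S$ of finite places, containing those above $2$, outside which $f$ is integral with nonsingular reduction and the following holds. For every finite extension $\kappa$ of the residue field not containing $\sqrt{-1}$, and every point of $\Gamma(\kappa)$, there is an admissible $g$ over $\kappa$ whose lines $\ell,\bar\ell$ meet at that point. To see this, spread out the statement of Step 1. In almost all characteristics, first $\ell$ and then $(g_1,\dots,g_N)$ only have to avoid hypersurfaces of bounded degree, which is possible when $\kappa$ is large.

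By Lemma \ref{oddpoint}, Krasner's lemma and weak approximation, there is an extension of $k$ of odd degree which has a complex place, and such that $\beta$ vanishes at some rational point over each of its completions above $S$. Replace $k$ by this extension, and $S$ by the set of places above it. Choose $P\in\P^2(k)$ close to the given points at the real places, with $\beta(P)$ trivial at $S$. The class $\beta(P)$ is nontrivial at all real places. Let $T$ be the set of finite places where it is nontrivial. For $v\in T$, the element $-1$ is not a square in the residue field, and $P$ reduces to a point of $\Gamma$.

Now choose $\ell$ vanishing at $P$, and then $g_1,\dots,g_N$, so that
\begin{itemize}
\item $g$ is admissible, and satisfies (R) at each real place;
\item $g$ has admissible reduction at each $v\in T$;
\item $\zeta$ is irreducible.
\end{itemize}
The first two conditions are achieved by weak approximation. For the third, note that $\zeta$ is a fibre of the finite map $R_{k(i)/k}\Gamma\to R_{k(i)/k}\P^1$ induced by projection from $P$, whose source is geometrically integral. So we can use Hilbert's irreducibility theorem, which is compatible with weak approximation \cite{ekedahl}. By (R) the closed point $\zeta$ lies on $C$.

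We check that the assumptions of Lemma \ref{goodlocal} hold at each $v\in T$. The construction of Step 1 gives a smooth projective model of $C$ over $\calo_v$. By (b) and (c), the closure of $\partial$ is \'etale away from $t=0$. Among the points of $B_0$, exactly two have the same reduction, namely the points $p\in\ell$ and $\bar p\in\bar\ell$ with the same reduction as $P$. So two distinct divisors $Z$ above $t=0$ can have the same reduction only if they differ by exchanging $p$ and $\bar p$. This exchange alters the parity of the type, so the closure of $\partial$ is \'etale above $t=0$ as well. The class $\gamma$ is unramified along the special fibre, over which the general conic is smooth, so it extends by purity.

Since $\gamma(m)=\beta(P)$ is nonzero at $v$, Lemma \ref{goodlocal} (1) gives a point $x_v\in\partial(k_v)$ with $m\cdot x_v$ odd. By the above description $x_v\in\zeta(k_v)$. For $v$ real, let $x_v\in\zeta(k_v)$ be the endpoint of the path in (R). We regard the points $x_v$ as places of the field $L=k(\zeta)$. Their number is even, since there is one for each place where $\beta(P)$ is nontrivial, and none of them splits in $L(i)$.

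\medskip
\noindent{\em Step 4: Reciprocity.} Let $S'$ be a finite set of finite places, disjoint from $T$, such that at all finite places outside $S'\cup T$ the assumptions of Lemma \ref{goodlocal} hold and the closure of $m$ avoids that of $\partial$. We choose elements $\tau_x\in k(x)^\times$ for $x\in\partial$. They are to be squares at all places above $S'$, and negative exactly at those real points of $\partial$ which lie on the paths of (R). In addition we impose the following conditions.
\begin{itemize}
\item For $x=\zeta$, the class $(-1,\tau_\zeta)\in\br L$ is nontrivial exactly at the places $x_v$. Such a class exists by class field theory. Multiplying $\tau_\zeta$ by a norm from $L(i)$ makes it a square above $S'$.
\item For $x$ of type $e$, the element $\tau_x$ is a norm from the quadratic algebra defined by $\chi_x$. This is compatible with the sign conditions, because $\chi_x$ is trivial at the real points on the paths.
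\item For the remaining $x$ not above $\infty$ we take $\tau_x=1$. The paths do not meet these points.
\end{itemize}
Let $\varphi\in k(C)^\times$ satisfy $\varphi(x)=\tau_x$ for all $x\in\partial$. We verify the local assumptions of Proposition \ref{move} for $\Xi=m+\dv\varphi$ and $n=2$.

At $v\in S'$ the point $m$ is split, and $\dv\varphi$ is trivial in $\pic(C_v,\partial)/2$ because the $\tau_x$ are squares. At the other finite places we apply Lemma \ref{goodlocal} (2). At the points $x_v$, both $m\cdot x_v$ and the valuation of $\tau_\zeta$ are odd. At any other point $x$ of $\partial_v$ we have $m\cdot x=0$ and $r_x(\gamma)\cup(\tau_x)=0$, so either $r_x(\gamma)=0$ or $\tau_x$ has even valuation.

Let $v$ be real. On an interval of $C^\circ(k_v)$, the divisor of $\varphi$ has odd degree exactly when $\varphi$ has opposite signs at the two ends. On a compact component it has even degree. By Lemma \ref{reallocal} and our choice of signs, $\Xi$ is therefore equivalent, modulo $2$ and modulo nonreal points, to a real point lying just beyond the endpoint $x_v$ of the path. Now $\gamma$ is nonzero at $m$. It stays nonzero along the path, since its residues at the interior points are trivial over $k_v$. It changes value at $x_v$, where the residue is $(-1)$. So the point beyond $x_v$ is split, as required.

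Let $G\in F(C)^\times$ be the value of $g(t)/z^2$ at the generic point of $\P^2$. It satisfies $(*)$, because $\gamma=\beta$ on the generic conic and $\beta$ vanishes in $F$. Lemma \ref{recip} gives $\rho(\Xi)=0$. At $t=0$ the function $G$ is a norm from $F(i)$, so $\rho(m)=\beta(P)\cup(G(m))=0$. Hence the right hand side of (\ref{recipeq}) vanishes in $H^3(F)$.

It remains to compute that side. If $x\in\partial$ is not above $\infty$, its term is the corestriction of $r_x(\gamma)\cup(G(x))\cup(\tau_x)$. For $x=\zeta$ this is zero because $G(x)$ is a norm from $F(i)$. For the other points it is zero because $r_x(\gamma)\cup(\tau_x)=0$. Above $\infty$ the class $\gamma$ is unramified and $G$ has a pole of odd order $N$. So what remains is the image of the constant class
$$\sum_{x\mapsto\infty}\cores_{k(x)/k}\big(\gamma(x)\cup(\tau_x)\big)\in H^3(k).$$
For each real place of $k$, exactly one real point above $\infty$ has $\tau_x<0$, namely the one on the path, and $\gamma$ is nonzero there. The displayed class is thus $\sum\omega_v=(-1,-1,-1)$. It vanishes in $F$, which completes the proof of Theorem \ref{six}. \qed

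\end{document}
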